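\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Compact Ricci solitons without symmetry]{Compact Ricci solitons without symmetry and base metrics for multiply warped products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact simply connected gradient shrinking Ricci solitons that are not Einstein and have no nontrivial isometries, even locally. Uncountably many of them exist in every sufficiently large dimension $N$, and their holonomy group is $SO(N)$. They are multiply warped products over a sphere of dimension $n\geq 3$. The existence theorem allows any $n+1$ positive Einstein manifolds of large dimension as fibers. We also show that a K\"ahler base cannot serve this purpose: a compact non-Einstein soliton warped over such a base always has a nontrivial Killing field.
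\end{abstract}

\maketitle

\section{Introduction}
Self-similar solutions of the Ricci flow on a compact manifold arise from gradient Ricci solitons \cite{per}, that is, from solutions of
$$\Ric+\nabla df=\lam g,\quad \lam\text{ constant}.$$
A compact soliton is Einstein exactly when its potential $f$ is constant. Otherwise it is shrinking, meaning that $\lam>0$.

The non-Einstein compact solitons in the literature owe their existence to K\"ahler geometry or to a group action. The examples of Koiso \cite{koi}, Cao \cite{cao}, Wang and Zhu \cite{wz} and Dancer and Wang \cite{dw} are K\"ahler. A compact, locally irreducible soliton that is neither Einstein nor K\"ahler, whose existence was a question of Tian and Cao (see \cite[Question 9.1]{der}), was found only recently by Buttsworth and Wood \cite{bw}. It has dimension eight and cohomogeneity one, and the proof is computer-assisted. In the K\"ahler case symmetry cannot be avoided, since $J\nabla f$ is a Killing field. Thus, to our knowledge, every non-Einstein compact soliton described so far has a nontrivial Killing field on its universal cover. This suggests asking whether a nonconstant potential always forces a symmetry. We show that it does not.

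Our setting is that of warped products. Maschler \cite{mas} calls the base metric of a warped product soliton a quasi-soliton, by analogy with the quasi-Einstein metrics of \cite{csw,lpp}. He studies quasi-solitons that are K\"ahler or conformally K\"ahler, assuming that the potential and the warping function are functionally dependent. With some further hypotheses, he finds only Riemannian products and quasi-Einstein metrics. Known constructions with several warping functions, such as those of B\"ohm \cite{boh} for Einstein metrics and of \cite{dw2} for steady solitons, also make all of these functions depend on one variable.

We go to the opposite extreme. The base is a sphere $S^n$ with $n\geq 3$, there are $n+1$ warping functions, and together they \emph{embed} the base in $\R^{n+1}$. When the dimensions of the fibers tend to infinity, the suitably scaled base equations converge to a system which is solved by the round sphere and its coordinate functions. This solution turns out to have no infinitesimal deformations other than reparametrizations, and so it persists for fibers of large finite dimension.

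Letting a fiber dimension tend to infinity is a familiar device, used in \cite[\S6]{per} and in the passage from quasi-Einstein metrics to solitons \cite{csw,case}. Our limit system is the soliton equation for the coupled flow of List \cite{list} and M\"uller \cite{mul}, with a quadratic potential added. Its round solution exists because the first eigenvalue of $S^n$ is less than twice the Einstein constant, an inequality known as a source of instability for Einstein metrics \cite{chi}. The gauge fixing is a variant of DeTurck's \cite{det}.

The main results are Theorems \ref{exist}, \ref{geom} and \ref{main}. The first gives a shrinking soliton on $S^n\times F_1\times\dots\times F_{n+1}$ for arbitrary closed positive Einstein manifolds $F_i$ of sufficiently large dimension. The second shows that this soliton is not Einstein, has generic holonomy, and has no Killing fields other than those of the fibers. The third states that \emph{in every sufficiently large dimension, some closed simply connected manifold carries uncountably many non-Einstein shrinking solitons with generic holonomy and no nontrivial local isometries}. The dimension bound comes from the implicit function theorem and is not computed here, so the question stays open in low dimensions.

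We collect formulas in \S\ref{prel} and derive the base equations in \S\ref{eqns}. K\"ahler bases are treated in \S\ref{kah}, without any assumption of functional dependence; later proofs do not rely on that section. The limit solution is studied in \S\ref{round} and perturbed in \S\ref{ex}. Isometries and holonomy are determined in \S\ref{sym}. The fibers used in Theorem \ref{main} are described in an appendix, \S\ref{app}.

\section{Preliminaries}\label{prel}
Manifolds are connected. We write $\delta$ for the divergence, with the sign for which $2\delta\Ric=ds$, where $s$ is the scalar curvature. On all tensors, $\Delta=\tr\nabla^2$. For a function $\theta$, the weighted operators on functions and on symmetric $2$-tensors are
$$\Delta_\theta u=\Delta u-g(\nabla\theta,\nabla u),\qquad \delta_\theta h=\delta h-h(\nabla\theta,\cdot).$$

Let $(B,g)$ and $(F_i,g_i)$, $i=1,\dots,r$, be Riemannian manifolds, with $k_i=\dim F_i$. Positive functions $\ell_i$ on $B$ determine the multiply warped product
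\begin{equation}\label{warp}
\ol g=g+\sum_i\ell_i^2g_i\quad\text{on}\quad M=B\times F_1\times\dots\times F_r.
\end{equation}
Quantities with no bar or fiber index refer to $g$. We use the standard curvature and connection formulas for such metrics, found in \cite{du}. For a function $f$ on $B$, the tensors $\ol\Ric$ and $\ol\nabla df$ are block diagonal. Their blocks on $TB$ are
\begin{equation}\label{hor}
\Ric-\sum_ik_i\ell_i^{-1}\nabla d\ell_i\qquad\text{and}\qquad \nabla df,
\end{equation}
and their blocks on $TF_i$ are, respectively,
\begin{equation}\label{ver}
\begin{aligned}
&\Ric_i-\Big[\Delta\log\ell_i+\sum_jk_j\,g(\nabla\log\ell_j,\nabla\log\ell_i)\Big]\ell_i^2g_i,\\
&g(\nabla f,\nabla\log\ell_i)\,\ell_i^2g_i.
\end{aligned}
\end{equation}
The curvature operator of $\ol g$ acts on mixed bivectors by
\begin{equation}\label{mixed}
\ol R(a\wedge v)=-\ell_i^{-1}(\nabla_a\nabla\ell_i)\wedge v,\qquad a\in TB,\ v\in TF_i.
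\end{equation}

Next, let $g_0$ be the metric of the unit sphere $S^n$ and $x=(x_1,\dots,x_{n+1})$ its inclusion in $\R^{n+1}$. Angle brackets denote the Euclidean inner product. A vector field on $S^n$ will be regarded as an $\R^{n+1}$-valued function or, through $g_0$, as a $1$-form, as needed. For $a,b\in\R^{n+1}$,
\begin{equation}\label{sph}
\begin{gathered}
\nabla dx_i=-x_ig_0,\qquad \sum_idx_i\otimes dx_i=g_0,\\
g_0(\nabla\la a,x\ra,\nabla\la b,x\ra)=\la a,b\ra-\la a,x\ra\la b,x\ra.
\end{gathered}
\end{equation}
The eigenvalues of $-\Delta$ on functions are $j(j+n-1)$, $j\geq0$.

For a symmetric $2$-tensor $h$ on $S^n$ put $\beta(h)=\delta h-\frac12d\,\tr h$. The first variations at $g_0$ in the direction $h$ of the Ricci tensor and of the Laplacian on functions are \cite[\S1.K]{bes}
\begin{equation}\label{var}
\begin{aligned}
2\,\Ric'(h)&=-\Delta h+2nh-2(\tr h)g_0+\Ll_{\beta(h)}g_0,\\
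\Delta'(h)u&=-g_0(h,\nabla du)-g_0(\beta(h),du).
\end{aligned}
\end{equation}
Finally, the Ricci identity gives, for any vector field $Z$,
\begin{equation}\label{beta}
\beta(\Ll_Zg_0)=\Delta Z+(n-1)Z.
\end{equation}

\section{The base equations}\label{eqns}
In what follows, the potential $f$ of a multiply warped product soliton is understood to be a function on the base. Set
\begin{equation}\label{subs}
\eps_i=k_i^{-1/2},\qquad y_i=\eps_i^{-1}\log\ell_i,\qquad \theta=f-\sum_ik_i\log\ell_i.
\end{equation}
For a fixed $\lam$, define an entire function of two variables by
$$p(\eps,z)=\frac{\lam}{2\eps^2}\left(e^{-2\eps z}-1+2\eps z\right),\qquad p(0,z)=\lam z^2.$$
Its $z$-derivative is $p'(\eps,z)=\lam(1-e^{-2\eps z})/\eps$. To a triple $u=(g,\theta,y)$ on $B$, with $y=(y_1,\dots,y_r)$, and to \emph{any} $\eps\in\R^r$, we associate
\begin{equation}\label{ETS}
\begin{aligned}
E&=\Ric+\nabla d\theta-\sum_idy_i\otimes dy_i-\lam g,\\
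T_i&=\Delta_\theta y_i+p'(\eps_i,y_i),\qquad T=(T_1,\dots,T_r),\\
S&=\Delta_\theta\theta+2\lam\theta+2\sum_ip(\eps_i,y_i).
\end{aligned}
\end{equation}

\begin{Proposition}\label{red}
With the substitutions \eqref{subs}, the $TB$ block of the equation $\ol\Ric+\ol\nabla df=\lam\ol g$ is $E=0$. If $\Ric_i=\lam g_i$ for all $i$, the full equation is equivalent to $E=0$, $T=0$.
\end{Proposition}
In fact, $\ell_i^{-1}\nabla d\ell_i=\nabla d\log\ell_i+d\log\ell_i\otimes d\log\ell_i$, so the first claim follows from \eqref{hor}. By \eqref{ver}, the $TF_i$ block reads $\lam\ell_i^{-2}-\Delta_\theta\log\ell_i=\lam$, which is $T_i=0$.

The three expressions \eqref{ETS} are tied together by a Bianchi identity. For a symmetric $2$-tensor $h$ and an $\R^r$-valued function $v$, let
$$\mathcal B_u(h,v)=\delta_\theta h-\tfrac12\,d\,\tr h+\sum_iv_i\,dy_i,$$
with divergence and trace taken with respect to $g$.
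\begin{Proposition}\label{bian}
For every $\eps$ and every triple $u$ of class $C^3$,
\begin{equation}\label{bi}
\mathcal B_u(E,T)=\tfrac12\,dS.
\end{equation}
\end{Proposition}
\begin{proof}
From $2\delta\Ric=ds$ and $\delta\nabla d\theta=d\Delta\theta+\Ric(\nabla\theta,\cdot)$ we obtain
$$\delta_\theta(\Ric+\nabla d\theta)=\tfrac12\,d\left(s+2\Delta\theta-|\nabla\theta|^2\right).$$
Also $\delta_\theta(dy_i\otimes dy_i)=(\Delta_\theta y_i)\,dy_i+\frac12d|\nabla y_i|^2$ and $\delta_\theta g=-d\theta$. Since $\tr E$ equals $s+\Delta\theta-\sum_i|\nabla y_i|^2$ plus a constant,
$$\delta_\theta E-\tfrac12\,d\,\tr E=\tfrac12\,d(\Delta_\theta\theta+2\lam\theta)-\sum_i(\Delta_\theta y_i)\,dy_i.$$
Adding $\sum_iT_i\,dy_i$ to both sides gives \eqref{bi}.
\end{proof}
Thus $S$ is constant whenever $E$ and $T$ vanish. When $\lam\neq0$, the equation $S=0$ merely fixes the additive constant in $\theta$.

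\section{K\"ahler bases}\label{kah}
This section explains why the base must be sought outside the K\"ahler class. For a single fiber there is a local reason. The following removes the functional dependence and genericity hypotheses from the reducibility theorem for K\"ahler quasi-solitons in \cite{mas}. The quasi-Einstein case is in \cite{csw}.
\begin{Proposition}
Let the base metric $g$ of a warped product soliton with one fiber be K\"ahler. Near any point where $d\ell\neq0$, it is the Riemannian product of a surface and a gradient K\"ahler-Ricci soliton, and $\ell$ is a function on the surface.
\end{Proposition}
\begin{proof}
Denote covariant derivatives in holomorphic coordinates by subscripts. The $(2,0)$ part of $E=0$ is $\theta_{ab}=y_ay_b$. On a K\"ahler manifold $\theta_{abc}$ is totally symmetric, so $y_{ac}y_b=y_{ab}y_c$. The $(1,1)$ part of $E=0$ shows that $\partial y\wedge\ol\partial y$ is closed, so $y_ay_{c\bar b}=y_cy_{a\bar b}$. Hence $y_{ab}$ is a multiple of $y_ay_b$, and $y_{a\bar b}$ is a multiple of $y_ay_{\bar b}$.

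It follows that $\nabla dy(v,\cdot)=0$ for all $v$ in the $J$-invariant distribution $\mathcal H=\{\nabla y,J\nabla y\}^\perp$. Therefore $\mathcal H$ is parallel, and $g$ splits locally, with $y$ constant along $\mathcal H$. Restricted to a leaf of $\mathcal H$, the equation $E=0$ is the soliton equation.
\end{proof}

For several fibers we use instead the eigenvalue estimate of Futaki \cite[\S2.4]{fut}. Warped product shrinkers with one fiber over a surface were treated earlier in \cite{car}.
\begin{Theorem}\label{kill}
Let $\ol g$ be a multiply warped product soliton whose base $(B,g,J)$ is closed and K\"ahler. Then $J\nabla f$ is a Killing field of $\ol g$. If $\dim B=2$, then $f$ is constant.
\end{Theorem}
\begin{proof}
Suppose $f$ is not constant, and use the measure $e^{-\theta}dV_g$ on $B$. On any gradient soliton, $\ol\Delta f-|\ol\nabla f|^2+2\lam f$ is constant. By \eqref{hor} and \eqref{ver}, this expression is $\Delta_\theta f+2\lam f$. Normalizing $f$ to have mean zero, we get $\Delta_\theta f=-2\lam f$. So $\lam>0$ and
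$$\|\ol\partial f\|^2=\tfrac12\|df\|^2=\lam\|f\|^2.$$
Let $\Box=\ol\partial^{\,*}\ol\partial$, with the adjoint taken in our measure. For a complex function $w$, let $\xi$ be the $(1,0)$ vector field dual to $\ol\partial w$. The weighted Bochner-Kodaira formula and $E=0$ give
\begin{align*}
\|\Box w\|^2&=\|\ol\partial\xi\|^2+\int_B(\Ric+\nabla d\theta)(\xi,\ol\xi)\,e^{-\theta}dV_g\\
&=\|\ol\partial\xi\|^2+\lam\|\ol\partial w\|^2+\sum_i\|dy_i(\xi)\|^2.
\end{align*}
Hence the positive eigenvalues of $\Box$ are at least $\lam$. The kernel of $\Box$ consists of the constants, and $f$ is orthogonal to it with Rayleigh quotient $\lam$. Therefore $\Box f=\lam f$, and for $w=f$ we must have $\ol\partial\xi=0$ and $dy_i(\xi)=0$. Thus $J\nabla f$ is a Killing field of $g$, and each $\ell_i$ is constant along both $\nabla f$ and $J\nabla f$. This proves the first claim.

If $\dim B=2$, the holomorphic field $\xi$ has isolated zeros, so all $\ell_i$ are constant. Then $(g,f)$ is a soliton on a closed surface, and $f$ is constant by \cite{ham}, a contradiction.
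\end{proof}

\section{The round solution}\label{round}
From now on
$$B=S^n,\quad n\geq3,\qquad r=n+1,\qquad \lam=\frac n2,\qquad t=\sqrt{\frac{n-2}2}.$$
At $\eps=0$, the system $E=T=S=0$ becomes
\begin{equation}\label{lim}
\begin{gathered}
\Ric+\nabla d\theta=\frac n2\,g+\sum_idy_i\otimes dy_i,\\
\Delta_\theta y+ny=0,\qquad \Delta_\theta\theta+n\theta+n|y|^2=0.
\end{gathered}
\end{equation}
Since $n-1=n/2+t^2$, it follows from \eqref{sph} that
$$u_0=(g_0,\,-t^2,\,tx)$$
solves \eqref{lim}. Note that $t$ would vanish for $n=2$, in keeping with Theorem \ref{kill}.

Let $L=(E',T',S')$ be the linearization of $(E,T,S)$ with respect to $u$ at $(\eps,u)=(0,u_0)$. We write variations of $(g,\theta,y)$ as $\dot u=(h,\varphi,v)$. The $\R^{n+1}$-valued function $v$ decomposes uniquely as
\begin{equation}\label{dec}
v=t(\psi x+Z),
\end{equation}
where $\psi$ is a function and $Z$ is a vector field on $S^n$. Diffeomorphisms preserve \eqref{lim}, so the Lie derivative
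$$\Ll_Zu_0=(\Ll_Zg_0,\,0,\,tZ)$$
lies in the kernel of $L$ for every $Z$. Rotations of $\R^{n+1}$, acting on $y$, also preserve \eqref{lim}. They contribute nothing further to the kernel, as their effect on $u_0$ is that of rotating $S^n$. This is the reason for taking exactly $n+1$ fibers.

\begin{Proposition}\label{nondeg}
Every smooth solution of $L\dot u=0$ has the form $\dot u=\Ll_Zu_0$.
\end{Proposition}
\begin{proof}
After subtracting $\Ll_Zu_0$, with $Z$ as in \eqref{dec}, we may assume that $v=t\psi x$. We must then show that $\dot u=0$. Write $\beta=\beta(h)$.

As $\sum_ix_i\,dx_i=0$, the variation of $\sum_idy_i\otimes dy_i$ is $2t^2\psi g_0=(n-2)\psi g_0$. By \eqref{var}, the equation $2E'=0$ therefore reads
\begin{equation}\label{l1}
-\Delta h+nh-2(\tr h)g_0+\Ll_{\beta+\nabla\varphi}\,g_0=2(n-2)\psi g_0.
\end{equation}
By \eqref{sph} and \eqref{var}, $\Delta'(h)x=(\tr h)x-\beta$. Moreover, $(\Delta+n)(\psi x)=(\Delta\psi)x+2\nabla\psi$, and varying $\theta$ in $\Delta_\theta x$ contributes $-\nabla\varphi$. The normal and tangential parts of $T'=0$ are thus
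\begin{equation}\label{l2}
\tr h=-\Delta\psi,\qquad \beta+\nabla\varphi=2\nabla\psi.
\end{equation}
Finally, $S'=0$ is
\begin{equation}\label{l3}
\Delta\varphi+n\varphi+n(n-2)\psi=0.
\end{equation}

Taking the trace of \eqref{l1} and inserting \eqref{l2}, we find
$$\Delta^2\psi+(n+4)\Delta\psi-2n(n-2)\psi=0.$$
On spherical harmonics with $-\Delta=\mu$, this operator is multiplication by
$$q(\mu)=\mu^2-(n+4)\mu-2n(n-2).$$
At the three lowest eigenvalues,
$$q(0)=-2n(n-2),\qquad q(n)=-2n^2,\qquad q(2n+2)=2(n-2).$$
The last value is positive, and $q$ is increasing for $\mu\geq2n+2$. So $q$ vanishes at no eigenvalue, and $\psi=0$.

Now \eqref{l2} gives $\tr h=0$ and $\beta+\nabla\varphi=0$. Equation \eqref{l1} reduces to $-\Delta h+nh=0$, whence $h=0$. Then $\beta=0$, so $\varphi$ is constant, and it vanishes by \eqref{l3}.
\end{proof}

\section{Existence}\label{ex}
Given the fiber dimensions $k_1,\dots,k_{n+1}$, we put
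$$K=\sum_ik_i,\qquad \nu=\left(\sqrt{k_1/K},\dots,\sqrt{k_{n+1}/K}\right),$$
so that $\nu$ is a unit vector in $\R^{n+1}$. The symbol $O(\eps)$ will stand for a function or tensor on $S^n$ whose $C^2$ norm is at most $C|\eps|$, with $C$ depending only on $n$.

\begin{Theorem}\label{exist}
For each $n\geq3$ there is an integer $k_0$ with the following property. Let $(F_i,g_i)$, $i=1,\dots,n+1$, be closed Einstein manifolds of positive scalar curvature and dimensions $k_i\geq k_0$, scaled so that $\Ric_i=\frac n2g_i$. Then there are a real-analytic metric $g$ and real-analytic functions $f$ and $\ell_i>0$ on $S^n$ for which the metric \eqref{warp} on $S^n\times F_1\times\dots\times F_{n+1}$ satisfies
$$\ol\Ric+\ol\nabla df=\tfrac n2\,\ol g.$$
The data $g$, $f$, $\ell_i$ depend on the fibers only through their dimensions, and, with $\eps_i$ and $y_i$ as in \eqref{subs},
\begin{equation}\label{est}
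g=g_0+O(\eps),\qquad y=tx+O(\eps),\qquad K^{-1/2}f=t\la\nu,x\ra+O(\eps).
\end{equation}
\end{Theorem}

\begin{proof}
We first fix a gauge. To $\dot u=(h,\varphi,v)$ associate the vector field
$$W(\dot u)=\beta(h)+\nabla\varphi-nZ,$$
where $Z$ is given by \eqref{dec} and all operators are those of $g_0$. The map $W$ is linear, and by \eqref{beta},
\begin{equation}\label{WZ}
W(\Ll_Zu_0)=\Delta Z-Z.
\end{equation}
Fix $\alpha\in(0,1)$. For $\eps\in\R^{n+1}$ and $u$ near $u_0$ in $C^{4,\alpha}$, define
$$\Phi(\eps,u)=\Big(E-\tfrac12\Ll_Wg_0,\ \ T+\frac n{2t}\,W,\ \ S\Big),\qquad W=W(u-u_0).$$
This is a smooth map into $C^{2,\alpha}$, and $\Phi(0,u_0)=0$.

We also need the second order linear operator on vector fields
$$Q_uX=\mathcal B_u\Big(\tfrac12\Ll_Xg_0,\ -\frac n{2t}\,X\Big).$$
As a map $C^{3,\alpha}\to C^{1,\alpha}$, it depends continuously on $u\in C^{4,\alpha}$. By \eqref{beta}, and since $\sum_iX_i\,dx_i$ is the $1$-form dual to $X$,
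$$Q_{u_0}X=\tfrac12\big(\Delta X+(n-1)X\big)-\tfrac n2X=\tfrac12(\Delta X-X).$$
This operator is invertible. Hence $Q_u$ is invertible for all $u$ near $u_0$.

We claim that the derivative $D=D_u\Phi(0,u_0):C^{4,\alpha}\to C^{2,\alpha}$ is an isomorphism. By \eqref{var}, the term $\frac12\Ll_Wg_0$ cancels the terms $\frac12\Ll_{\beta(h)}g_0+\nabla d\varphi$ in $E'$. Consequently
$$D(h,\varphi,v)=\left(-\tfrac12\Delta h,\ \Delta v,\ \Delta\varphi\right)+\text{terms of order at most one}.$$
So $D$ is elliptic and Fredholm of index zero, and it suffices to prove that it is injective. Let $D\dot u=0$. Then $\dot u$ is smooth and, with $W=W(\dot u)$,
$$E'=\tfrac12\Ll_Wg_0,\qquad T'=-\frac n{2t}\,W,\qquad S'=0.$$
Since $E$ and $T$ vanish at $(0,u_0)$, linearizing \eqref{bi} gives $\mathcal B_{u_0}(E',T')=\frac12dS'$. This says that $Q_{u_0}W=0$, so $W=0$ and $L\dot u=0$. By Proposition \ref{nondeg}, $\dot u=\Ll_Zu_0$ for some $Z$. Now \eqref{WZ} yields $\Delta Z-Z=0$. Hence $Z=0$, which proves the claim.

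The implicit function theorem now provides, for all sufficiently small $\eps\in\R^{n+1}$, a solution $u=u(\eps)$ of $\Phi(\eps,u)=0$ with
\begin{equation}\label{close}
\|u-u_0\|_{C^{4,\alpha}}\leq C|\eps|.
\end{equation}
For this solution $E=\frac12\Ll_Wg_0$, $T=-\frac n{2t}W$ and $S=0$, so \eqref{bi} becomes $Q_uW=0$. For small $\eps$ it follows that $W=0$, and therefore
$$E=0,\qquad T=0.$$
The second order system $\Phi(\eps,u)=0$ is real-analytic in all its arguments. It is elliptic at $u(\eps)$ for small $\eps$, as ellipticity is an open condition. By Morrey's theorem \cite{mor}, $u(\eps)$ is real-analytic.

Choose $k_0$ so large that the above applies to $\eps_i=k_i^{-1/2}$ whenever all $k_i\geq k_0$. Set
$$\ell_i=e^{\eps_iy_i},\qquad f=\theta+\sum_i\sqrt{k_i}\,y_i,$$
in accordance with \eqref{subs}. By Proposition \ref{red}, $\ol g$ is a soliton with potential $f$. Finally, $K^{-1/2}f=\la\nu,y\ra+K^{-1/2}\theta$ and $K^{-1/2}\leq|\eps|$, so \eqref{est} follows from \eqref{close}.
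\end{proof}

Each of these solitons is also a warped product with a single fiber $F_j$. Its base, the product of $S^n$ and the remaining fibers, is then a closed quasi-soliton in the sense of \cite{mas}. If $k_j$ is the smallest of the dimensions, then $\nu_j^2\leq1/(n+1)$. For large $k_0$, \eqref{est} then shows that $df\wedge d\ell_j$ does not vanish identically. So this quasi-soliton lies outside the functionally dependent class considered there.

\section{Isometries and holonomy}\label{sym}
Let $(M,\ol g)$ be a soliton given by Theorem \ref{exist}, and let $N=n+K$ be its dimension. We will increase $k_0$ finitely many times, by amounts depending only on $n$. In particular, we assume that $k_0>n$, and that $y:S^n\to\R^{n+1}$ is injective. The latter holds for large $k_0$ because $y$ is $C^1$-close to the embedding $tx$.

The key observation is that the Ricci tensor detects the fibers. By \eqref{hor}, \eqref{ver} and the soliton equation, the endomorphism $\lam-\ol\Ric$ acts as $\nabla df$ on $TB$, and on $TF_i$ as multiplication by
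$$\sigma_i=g(\nabla f,\nabla\log\ell_i).$$

\begin{Lemma}\label{eig}
If $k_0$ is large enough, there is an open dense set $B^*\subset S^n$ over which the eigenspaces of $\ol\Ric$ of dimension greater than $n$ are exactly $TF_1,\dots,TF_{n+1}$.
\end{Lemma}
\begin{proof}
It is enough that, on an open dense set, the $\sigma_i$ are distinct and none of them is an eigenvalue of $\nabla df$. By analyticity, we need only check that none of the functions $\sigma_i-\sigma_j$, for $i\neq j$, and $\det(\nabla df-\sigma_ig)$ vanishes identically.

We have $\log\ell_i-\log\ell_j=(\eps_i^2+\eps_j^2)^{1/2}\la b,y\ra$ for a unit vector $b$. By \eqref{sph} and \eqref{est}, $\sigma_i-\sigma_j$ is therefore a positive constant multiple of a function that differs by at most $C|\eps|$ from
$$t^2\big(\la\nu,b\ra-\la\nu,x\ra\la b,x\ra\big).$$
For any unit vectors $\nu$ and $b$, the maximum and minimum of $\la\nu,x\ra\la b,x\ra$ on $S^n$ are $\frac12(\la\nu,b\ra\pm1)$. They differ by $1$, so $\sigma_i-\sigma_j$ is nonconstant for small $\eps$.

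At a maximum point of $f$, all the $\sigma_i$ vanish. By \eqref{est}, $\la\nu,x\ra$ is close to $1$ at this point, so $K^{-1/2}\nabla df$ is close to $-tg_0$ there. Hence the determinants do not vanish at this point.
\end{proof}

In the next statement, $M'$ is the soliton built from the same $g$, $f$, $\ell_i$ and from Einstein fibers $(F_i',g_i')$ of the same dimensions $k_i$. The case $M'=M$ is allowed.
\begin{Proposition}\label{iso}
Let $\Psi$ be an isometry from a connected open set $U\subset M$ onto an open subset of $M'$. There is a permutation $\pi$ such that $\Psi$ is locally a product of a local isometry $\Psi_0$ of $(S^n,g)$ and local isometries $\Psi_i:F_i\to F'_{\pi(i)}$. If $\pi$ is the identity, so is $\Psi_0$. If $U=M$, the product decomposition of $\Psi$ is global.
\end{Proposition}
\begin{proof}
For each permutation $\pi$, let $U_\pi$ be the set of points of $U$ at which $d\Psi(TF_i)=TF'_{\pi(i)}$ for all $i$. These finitely many sets are disjoint and closed in $U$. As $\Psi$ preserves the Ricci tensor, Lemma \ref{eig} shows that their union is dense. Hence they cover $U$, and by connectedness $U=U_\pi$ for one $\pi$. Being an isometry, $\Psi$ then also preserves $TB$. So it is a product of maps of the factors, locally in general and globally if $U=M$. Comparing the metrics gives $\Psi_0^*g=g$ and
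$$(\ell_{\pi(i)}\circ\Psi_0)^2\,\Psi_i^*g'_{\pi(i)}=\ell_i^2g_i.$$
Thus $\Psi_i$ is a homothety. The two fibers have the same nonzero Einstein constant, so $\Psi_i$ is an isometry and $\ell_{\pi(i)}\circ\Psi_0=\ell_i$. If $\pi$ is the identity, this says that $y\circ\Psi_0=y$, and $y$ is injective.
\end{proof}

\begin{Theorem}\label{geom}
If $k_0$ is large enough, the solitons of Theorem \ref{exist} have the following properties.
\begin{enumerate}
\item The metric $\ol g$ is not Einstein, and the restricted holonomy group of every connected open subset of $M$ is $SO(N)$. In particular, $\ol g$ is locally irreducible and nowhere locally K\"ahler.
\item Every local Killing field of $\ol g$ is locally a sum of Killing fields of the fibers.
\item If no two of the fibers are isometric, the isometry group of $\ol g$ is the product of the isometry groups of the fibers.
\end{enumerate}
\end{Theorem}
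\begin{proof}
Lemma \ref{eig} shows that $\ol g$ is not Einstein. By \eqref{sph} and \eqref{est}, the tensor
$$\eps_i^{-1}\ell_i^{-1}\nabla d\ell_i=\nabla dy_i+\eps_i\,dy_i\otimes dy_i$$
differs pointwise from $-tx_ig_0$ by at most $C|\eps|$. Hence, for small $\eps$, all the $\nabla d\ell_i$ are nondegenerate at $x=(1,\dots,1)/\sqrt{n+1}$. At a point of $M$ over $x$, \eqref{mixed} shows that the image of the curvature operator contains every $a\wedge v$ with $a$ tangent to the base and $v$ orthogonal to it. These elements generate $\mathfrak{so}(N)$. Indeed, for orthonormal pairs $a,a'$ and $v,v'$ of such vectors,
$$[a\wedge v,a\wedge v']=\pm\,v\wedge v',\qquad [a\wedge v,a'\wedge v]=\pm\,a\wedge a'.$$
So the restricted holonomy group of $M$ is $SO(N)$. Einstein metrics are real-analytic \cite[Theorem 5.26]{bes}, hence so is $\ol g$. Its local and restricted holonomy groups therefore agree \cite[Theorem II.10.8]{kn}. This proves (1).

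For (2), apply Proposition \ref{iso} to the local flow of the Killing field. For small times the permutation is the identity, by continuity.

For (3), the hypothesis forces $\pi$ to be the identity for any global isometry, which is then a product of isometries of the fibers. Conversely, every such product preserves $\ol g$.
\end{proof}

It remains to choose fibers that have no isometries. Let $X=\CP^2\#\,6\,\ol{\CP}{}^2$ be the smooth manifold underlying a nonsingular cubic surface.

\begin{Theorem}\label{main}
For every sufficiently large $N$, write $N=n+4m$ with $3\leq n\leq6$. The closed simply connected $N$-manifold $S^n\times X^m$ carries uncountably many pairwise non-homothetic gradient shrinking Ricci solitons, each with the following properties:
\begin{enumerate}
\item it is not Einstein, and its holonomy group is $SO(N)$;
\item its isometry group is trivial;
\item every isometry between connected open subsets is the identity, so that no open subset carries a nontrivial Killing field.
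\end{enumerate}
\end{Theorem}
\begin{proof}
For large $N$ we can write $m=m_1+\dots+m_{n+1}$ with all $4m_i\geq k_0$. Fix such a partition. Choose $m$ pairwise non-isometric metrics on $X$ from Proposition \ref{cubic}, with Einstein constant $n/2$. Divide them into groups of sizes $m_i$, and let $F_i$ be the Riemannian product of the $i$th group. By uniqueness of the de Rham decomposition, the $F_i$ are pairwise non-isometric and have trivial isometry groups.

Theorems \ref{exist} and \ref{geom} now give a soliton satisfying (1) and (2). In a complete, simply connected, real-analytic Riemannian manifold, an isometry between connected open sets extends to a global one \cite[Corollary VI.6.4]{kn}. Hence (2) implies (3).

By Proposition \ref{iso} and the de Rham theorem, the isometry class of the soliton determines the chosen set of $m$ isometry classes of metrics on $X$. There are uncountably many such sets. Lastly, tracing and integrating the soliton equation shows that all these solitons have average scalar curvature $Nn/2$. So a homothety between two of them is an isometry.
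\end{proof}

\section{Appendix: Einstein fibers without isometries}\label{app}
The following is a consequence of known results on cubic surfaces.
\begin{Proposition}\label{cubic}
For any $\lam>0$, the manifold $X$ carries uncountably many pairwise non-isometric metrics with $\Ric=\lam g$, each irreducible and with trivial isometry group.
\end{Proposition}
\begin{proof}
By Tian's theorem \cite{tian}, every nonsingular cubic surface in $\CP^3$ has a K\"ahler-Einstein metric, which we scale to have Einstein constant $\lam$. This metric is irreducible, since otherwise the de Rham theorem would make $X$ a product of two $2$-spheres, whereas $b_2(X)=7$.

Its only parallel orthogonal complex structures are $\pm J$. Indeed, another one with the same orientation would make the metric Ricci-flat, while one with the opposite orientation would commute with $J$ and split the metric. An isometry between two of these surfaces is therefore holomorphic or antiholomorphic. As the embeddings are anticanonical, it extends to a holomorphic or antiholomorphic automorphism of $\CP^3$.

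Nonsingular cubics form an open subset of $\CP^{19}$, which has real dimension $38$. A generic one has no nontrivial projective automorphism, by a theorem of Matsumura and Monsky \cite{mm}. If such a cubic has an antiholomorphic automorphism, then it is preserved by an antiholomorphic involution of $\CP^3$. These involutions form a manifold of real dimension $15$, and the cubics preserved by any one of them form a set of real dimension at most $19$. Since $15+19<38$, almost every cubic has trivial isometry group.

Finally, the cubics giving a fixed isometry class lie in at most two orbits of $PGL_4(\mathbb C)$. Each orbit has real dimension at most $30$, and so has measure zero. Hence uncountably many isometry classes occur.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bes} A. L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.
\bibitem{boh} C. B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math. 134 (1998), 145--176.
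\bibitem{bw} T. Buttsworth and H. Wood, \emph{A compact non-K\"ahler gradient shrinking Ricci soliton}, arXiv:2611.20552.
\bibitem{cao} H.-D. Cao, \emph{Existence of gradient K\"ahler-Ricci solitons}, in: Elliptic and parabolic methods in geometry, A K Peters, 1996, 1--16.
\bibitem{chi} H.-D. Cao, R. S. Hamilton and T. Ilmanen, \emph{Gaussian densities and stability for some Ricci solitons}, arXiv:math/0404165.
\bibitem{car} T. Carson, \emph{A Pohozaev identity on warped product solitons}, arXiv:1602.01055.
\bibitem{case} J. S. Case, \emph{Smooth metric measure spaces and quasi-Einstein metrics}, Internat. J. Math. 23 (2012), 1250110.
\bibitem{csw} J. S. Case, Y.-J. Shu and G. Wei, \emph{Rigidity of quasi-Einstein metrics}, Differential Geom. Appl. 29 (2011), 93--100.
\bibitem{dw2} A. S. Dancer and M. Y. Wang, \emph{Some new examples of non-K\"ahler Ricci solitons}, Math. Res. Lett. 16 (2009), 349--363.
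\bibitem{dw} A. S. Dancer and M. Y. Wang, \emph{On Ricci solitons of cohomogeneity one}, Ann. Global Anal. Geom. 39 (2011), 259--292.
\bibitem{der} A. Derdzinski, \emph{Ricci solitons} (in Polish), Wiad. Mat. 48 (2012), 1--32.
\bibitem{det} D. M. DeTurck, \emph{Deforming metrics in the direction of their Ricci tensors}, J. Differential Geom. 18 (1983), 157--162.
\bibitem{du} F. Dobarro and B. \"Unal, \emph{Curvature of multiply warped products}, J. Geom. Phys. 55 (2005), 75--106.
\bibitem{fut} A. Futaki, \emph{K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. 1314, Springer, Berlin, 1988.
\bibitem{ham} R. S. Hamilton, \emph{The Ricci flow on surfaces}, Contemp. Math. 71 (1988), 237--262.
\bibitem{kn} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry}, Vol. I, Interscience, New York, 1963.
\bibitem{koi} N. Koiso, \emph{On rotationally symmetric Hamilton's equation for K\"ahler-Einstein metrics}, Adv. Stud. Pure Math. 18-I (1990), 327--337.
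\bibitem{list} B. List, \emph{Evolution of an extended Ricci flow system}, Comm. Anal. Geom. 16 (2008), 1007--1048.
\bibitem{lpp} H. L\"u, D. N. Page and C. N. Pope, \emph{New inhomogeneous Einstein metrics on sphere bundles over Einstein-K\"ahler manifolds}, Phys. Lett. B 593 (2004), 218--226.
\bibitem{mas} G. Maschler, \emph{Conformally K\"ahler Ricci solitons and base metrics for warped product Ricci solitons}, Pacific J. Math. 286 (2017), 361--384.
\bibitem{mm} H. Matsumura and P. Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. 3 (1963/64), 347--361.
\bibitem{mor} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. 80 (1958), 198--218.
\bibitem{mul} R. M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 101--142.
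\bibitem{per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{tian} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990), 101--172.
\bibitem{wz} X.-J. Wang and X. Zhu, \emph{K\"ahler-Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. 188 (2004), 87--103.
\end{thebibliography}

\end{document}
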